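# EKEDAHL-OORT STRATA AND THE TATE CONJECTURE FOR UNITARY SHIMURA VARIETIES

Claude

*Autonomous unpublished manuscript*

The reduction modulo $p$ of a Shimura variety often has many more Tate classes than can be explained by cycles coming from characteristic $0$. The Tate conjecture predicts new algebraic cycles, and the stratifications that exist only in characteristic $p$ are a natural place to look for them. For the middle cohomology this has been done by Tian and Xiao [24], by Helm, Tian and Xiao [12], and by Xiao and Zhu [29]. They use the irreducible components of the basic Newton stratum. Their results concern Hecke eigenspaces whose Satake parameter at $p$ is sufficiently general. This leaves out the cohomology far from the middle degree, which is non-tempered. In characteristic $0$ that part of the cohomology was studied with theta series by Bergeron, Millson and Moeglin [3], who proved the Hodge conjecture for compact arithmetic ball quotients of simple type in a range of degrees.

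Here we use the Ekedahl-Oort stratification, introduced in [18]. By the dimension formula of Moonen [16], the stratum with index $w$ has dimension $\ell(w)$. On a proper Shimura variety the strata are affine, by Boxer [6] and Goldring and Koskivirta [9]. So the union of the strata of dimension at most $m$ behaves like the $m$-skeleton of a cell complex: it carries all homology of degree at most $m$. Further, strata of small dimension are covered by Deligne-Lusztig varieties, as in the work of Vollaard and Wedhorn [28] and Görtz and He [10]. What is missing is a supply of cycles on these Deligne-Lusztig varieties, and providing it is the main work of this paper.

To state the result, let $X$ be the special fibre over $\overline{\mathbb F}_p$ of a PEL Shimura variety attached to a unitary group in $n\geq 3$ variables, at a prime $p>2$ of good reduction. The signatures are arbitrary, and the group may come from a division algebra. We assume that the reduction is *inert*. This is defined in 3.1.1; it holds if all primes above $p$ of the totally real field are inert in the CM field. Let $d=\dim X>0$, and let $l\neq p$ be a prime.

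*Theorem. — Suppose $X$ is proper.*

*(i) For every $j<n/4$, the whole of $H^{2d-2j}(X,\overline{\mathbb Q}_l)$ is spanned by classes of algebraic cycles of dimension $j$. More generally, for every $i<n/2$ the space $H^{2d-i}(X,\overline{\mathbb Q}_l)$ is spanned by the images of algebraic correspondences from powers of a supersingular elliptic curve.*

*(ii) If $n\geq 7$, then $H^2(X,\overline{\mathbb Q}_l)$ is spanned by divisor classes.*

*In particular, the Tate conjecture holds on $X$ for cycles of dimension less than $n/4$, and for divisors if $n\geq 7$.*

There is no genericity hypothesis, and the proof does not use automorphic forms. In general the classes in question do not lift to Hodge classes; see 3.3. The theorem falls short of the full Tate conjecture for $X$, as it says nothing about the remaining degrees or about split primes. For the basic locus we do get all degrees: in 3.2.3 we show that its pure homology of even degree is spanned by algebraic cycles.

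Both results rest on Theorem 2.1.2, which gives the Tate conjecture for the compactified Deligne-Lusztig varieties of all finite unitary groups. We prove it by realizing the theta correspondence between $U_n(q)$ and $U_m(q)$ through algebraic cycles. Some preliminaries on homology and line bundles are collected in §1. Deligne-Lusztig varieties are treated in §2, and Shimura varieties in §3.

## §1. Cycles on varieties over $\overline{\mathbb F}_p$

### 1.1. Pure homology

We work over $k=\overline{\mathbb F}_p$. Varieties are reduced and quasi-projective, but may be reducible. Cohomology has coefficients in $\overline{\mathbb Q}_l$, and we omit Tate twists. We fix a supersingular elliptic curve $E$.

**1.1.1.** For a variety $Z$ let $H_i(Z)$ be the dual of $H^i_c(Z)$. Its Frobenius weights are at least $-i$. Write $P_i(Z)$ for the part of weight $-i$. If $Z$ is smooth and projective then $P_i(Z)=H_i(Z)$. If $Z'\subset Z$ is closed, with complement $U$, then taking the part of weight $-i$ in the localization sequence gives an exact sequence
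$$P_i(Z')\longrightarrow P_i(Z)\longrightarrow P_i(U)\longrightarrow 0.\tag{1.1.1.1}$$

A proper surjective morphism $Y\to Z$ induces a surjection on $P_i$. Indeed, over a dense open $U\subset Z$ we can find a closed subvariety of $Y_U$ that is finite, flat and surjective over $U$. Its homology maps onto that of $U$, by the trace map. Now use (1.1.1.1) and noetherian induction.

**1.1.2.** A cycle on $E^N\times Z$ has a class in $H_*(E^N)\otimes P_*(Z)$. Contracting it with an element of $H^*(E^N)$ gives an element of $P_*(Z)$. Let $S_*(Z)$ be the span of all elements obtained in this way, for all $N\geq 0$. Let $A_*(Z)$ be the span of those with $N=0$, that is, of the cycle classes.

Since $\operatorname{End}(E)$ has rank $4$, the even cohomology of $E^N$ is generated by divisor classes. Hence
$$S_{2j}(Z)=A_{2j}(Z).\tag{1.1.2.1}$$
Both $A_*$ and $S_*$ are preserved by proper push-forward, flat pull-back, exterior products and first Chern classes of line bundles. They are also preserved by algebraic correspondences between smooth projective varieties.

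We say that $Z$ has *property* (A) if $P_*(Z)=A_*(Z)$, and *property* (S) if $P_*(Z)=S_*(Z)$. If a finite group $\Gamma$ acts on $Z$, we say that $(Z,\Gamma)$ has (A) if $P_*(Z)^\Gamma\subset A_*(Z)$, and likewise for (S). This is equivalent to the same property for $Z/\Gamma$. Conditions like (A), and their formal properties, go back to Jannsen [13]; see also Totaro [25].

**1.1.3.** *Lemma. — Each of the properties* (A) *and* (S) *satisfies the following rules, also in the presence of a finite group action.*

*(i) It passes to open subvarieties. If it holds for a closed subvariety of $Z$ and for its complement, then it holds for $Z$.*

*(ii) It passes to products and to images under proper surjective morphisms. It is invariant under universal homeomorphisms.*

*(iii) If $T\to Z$ is an affine space bundle, or a torsor under a connected solvable group, then it holds for $T$ if and only if it holds for $Z$.*

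*Proof.* Parts (i) and (ii) follow from 1.1.1 and the Künneth formula, because a cycle on an open subset extends by closure.

For an affine space bundle, pull-back is bijective on homology and surjective on Chow groups. This remains true after multiplying by $E^N$, which proves (iii) in this case. By filtering the solvable group we are left with a $\mathbb G_m$-torsor. Applying (1.1.1.1) to the zero section of the associated line bundle we get an exact sequence
$$P_{i+2}(Z)\xrightarrow{\ c_1\ }P_i(Z)\longrightarrow P_{i+2}(T)\longrightarrow 0,$$
in which $S_i(Z)$ maps onto $S_{i+2}(T)$. So (S) for $Z$ implies (S) for $T$. Conversely, (S) for $T$ gives $P_i(Z)=S_i(Z)+c_1P_{i+2}(Z)$, and we conclude by descending induction on $i$.

The proof for (A) is the same. With a group action, take invariants throughout. ∎

In particular, both properties depend only on the perfection of $Z$.

**1.1.4.** *Lemma* (Shioda and Katsura [21]). *— Let $q$ be a power of $p$. The hypersurface $x_0^{q+1}+\cdots+x_N^{q+1}=0$ in $\mathbb P^N$ has property* (S).

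*Proof.* For $N\leq 1$ this is trivial. For $N=2$ it is the Hermitian curve, whose Jacobian is isogenous to a power of $E$.

For $N\geq 3$ write the equation as $a+b=0$, with $a=x_0^{q+1}+x_1^{q+1}$. The locus $a\neq 0$ is a finite quotient of the product of the affine hypersurfaces $a=1$ and $b=-1$. The locus $a=0$ is the disjoint union of the projective hypersurfaces $\{a=0\}\subset\mathbb P^1$ and $\{b=0\}\subset\mathbb P^{N-2}$ and a $\mathbb G_m$-torsor over their product. Now use 1.1.3 and induction on $N$. ∎

### 1.2. Line bundles

The next lemma is a Lefschetz theorem in which arbitrary singularities are allowed along the divisor. Frobenius is used in a similar way by Bhatt and de Jong [4]. For the use of hyperplane sections in the Tate conjecture for divisors, compare Morrow [17].

**1.2.1.** *Lemma. — Let $Z$ be a projective variety of pure dimension at least $4$. Let $h$ be a section of an ample line bundle $L$, and suppose that $U=\{h\neq 0\}$ is smooth and dense. Let $D=Z\setminus U$, with its reduced structure. Then the cokernel of $\operatorname{Pic}(Z)\to\operatorname{Pic}(D)$ is a $p$-primary torsion group.*

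*Proof.* Let $I\cong L^{-1}$ be the ideal generated by $h$, and let $D_a$ be the subscheme defined by $I^a$. Let $\omega^\bullet$ be the dualizing complex of $Z$. For large $a$, duality and Serre vanishing identify the dual of $H^i(Z,I^a)$ with $H^0\big(Z,\mathcal H^{-i}(\omega^\bullet)\otimes L^a\big)$. For $i\leq 3$ the sheaf $\mathcal H^{-i}(\omega^\bullet)$ vanishes on $U$, so it is killed by some power $h^c$. Thus $H^i(I^a)\to H^i(I^{a-c})$ is zero for $i\leq 3$ and all large $a$.

It follows that, for large $a$, the map
$$H^2(I^a/I^{2a})\longrightarrow H^2(I^{a-2c}/I^{2a-2c})$$
is zero. Indeed, the boundary of a class dies in $H^3(I^{2a-c})$. So its image in $H^2(I^{a-c}/I^{2a-c})$ comes from $H^2(I^{a-c})$, and this group maps to zero in $H^2(I^{a-2c})$.

The obstruction to extending a line bundle from $D_a$ to $D_{2a}$ lies in $H^2(I^a/I^{2a})$. By functoriality of obstructions we conclude that, for any line bundle on $D_a$, its restriction to $D_{a-2c}$ extends to $D_{2a-4c}$.

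Now let $\mathcal L\in\operatorname{Pic}(D)$, and fix a large $a>4c$. A power of the absolute Frobenius of $D_a$ factors through $D$, so some $\mathcal L^{p^e}$ extends to $D_a$. Iterating the previous step, we extend $\mathcal L^{p^e}$ to the formal completion of $Z$ along $D$.

We apply Grothendieck's algebraization theorem in the following form [23]: if $\operatorname{depth}\mathcal O_{Z,x}+\dim\overline{\{x\}}>2$ for all $x\in U$, then every vector bundle on the formal completion comes from an open neighbourhood of $D$. The hypothesis holds because $U$ is smooth of dimension at least $4$. The complement of such a neighbourhood is proper and lies in the affine variety $U$. So it is a finite set of smooth points, and the line bundle extends across it. ∎

**1.2.2.** *Lemma. — Let $\pi\colon Y\to Z$ be a surjective morphism of projective varieties. Suppose $Y$ is smooth and $H^2(Y)$ is spanned by divisor classes. Then $\pi^*H^2(Z)$ is spanned by the classes $\pi^*c_1(\mathcal L)$ with $\mathcal L\in\operatorname{Pic}(Z)$.*

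*Proof.* Let $R=(Y\times_ZY)_{\rm red}$. Consider the condition on a class in $H^2(Y)=\operatorname{NS}(Y)\otimes\overline{\mathbb Q}_l$ that its two pull-backs to $R$ have the same degree on every curve. It is given by linear equations with rational coefficients, and it holds on $\pi^*H^2(Z)$. So it suffices to show that a line bundle $\mathcal M$ on $Y$ satisfying this condition has a power that comes from $Z$.

On a projective scheme over $\overline{\mathbb F}_p$ a numerically trivial line bundle is torsion ([14], Lemma 2.16). After replacing $\mathcal M$ by a power, its two pull-backs to $R$ are therefore isomorphic. The defect in the cocycle condition is a unit on the reduced triple fibre product, hence a root of unity. After taking another power we have a descent datum on the perfections. It is effective by Bhatt and Scholze [5], Thm. 4.1. Finally, the Picard group of the perfection of $Z$ is $\operatorname{Pic}(Z)[1/p]$. ∎

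## §2. Deligne-Lusztig varieties of unitary groups

### 2.1. Statement of the result

**2.1.1.** Let $G$ be a connected reductive group over $k$ with a Frobenius endomorphism $F$, and let $\mathcal B$ be its variety of Borel subgroups. For $w$ in the Weyl group, $X(w)$ is the variety of all $B'\in\mathcal B$ such that $B'$ and $F(B')$ are in relative position $w$.

Let $\mathbf s=(s_1,\ldots,s_t)$ be a word in the simple reflections, not necessarily reduced. A *gallery of type* $\mathbf s$ is a sequence $(B_0,\ldots,B_t)$ in which $B_{i-1}$ and $B_i$ are equal or in relative position $s_i$. Let $\overline X(\mathbf s)$ be the variety of galleries with $B_t=F(B_0)$. It is smooth and projective. If $\mathbf s$ is a reduced word for $w$, then $X(w)$ is a dense open subset of $\overline X(\mathbf s)$. Its complement is a normal crossings divisor, whose closed strata are the varieties attached to the subwords of $\mathbf s$. See [7], §9.

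**2.1.2.** *Theorem. — Suppose the adjoint group of $G$, with its rational structure, is a product of groups of the form $\operatorname{Res}_{\mathbb F_q/\mathbb F_p}\mathrm{PU}_n$ and $\operatorname{Res}_{\mathbb F_{q^2}/\mathbb F_p}\mathrm{PGL}_n$. Then all varieties $\overline X(\mathbf s)$ and $X(w)$ have property* (S). *In particular, the even cohomology of $\overline X(\mathbf s)$ is spanned by algebraic cycles.*

**2.1.3.** By 1.1.3(i) we need only consider $\overline X(\mathbf s)$. This variety depends only on the adjoint group, and its formation is compatible with products.

For a restriction of scalars, $F$ permutes the factors cyclically. Concatenating the galleries in the successive factors identifies the perfection of $\overline X(\mathbf s)$ with that of a variety of the same kind for one factor.

Finally, $\operatorname{Res}_{\mathbb F_{q^2}/\mathbb F_q}\mathrm{GL}_n$ is the Levi factor of a rational parabolic subgroup of $U_{2n}$. For a word in this Levi factor, the variety attached to $U_{2n}$ is a disjoint union of copies of the one attached to the Levi factor.

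So it suffices to treat the unitary group $U_n$ over $\mathbb F_q$. We shall do this by induction on $n$.

### 2.2. Construction of correspondences

**2.2.1.** Let $V=k^n$ and $V'=k^m$, with $n\geq 2$ and $m\geq 1$. Put
$$G=\mathrm{GL}(V)\times\mathrm{GL}(V'),\qquad M=V\otimes V'.$$
On each factor of $G$ let $F(g)=J\,{}^t(g^{(q)})^{-1}J$, where $J$ is the anti-diagonal permutation matrix. Then $G^F=U_n(q)\times U_m(q)$, and the upper triangular Borel subgroup $B$ is $F$-stable.

Define $F\colon M\to M^\vee$ by $F(f)=(J\otimes J)f^{(q)}$. With the contragredient action on $M^\vee$ we have $F(gf)=F(g)F(f)$. Hence $G^F$ acts on the smooth Hermitian hypersurface
$$\mathcal Q=\big\{[f]\in\mathbb P(M)\bigm|\langle f,F(f)\rangle=0\big\}.$$
By 1.1.4, $\mathcal Q$ has property (S).

For a word $\mathbf s$ of length $t$, let $\Pi(\mathbf s)=B\times P_{s_1}\times\cdots\times P_{s_t}$, where the $P_{s_i}$ are the minimal parabolic subgroups. An element of $\Pi(\mathbf s)$ acts on $M$ and on $M^\vee$ through the product of its entries. Let $G(\mathbf s)$ be the variety of pairs consisting of an element $h\in G$ and a gallery of type $\mathbf s$ from $B$ to $hBh^{-1}$. Taking partial products makes $\Pi(\mathbf s)$ a $B^t$-torsor over $G(\mathbf s)$.

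**2.2.2.** We need two facts about the action of $B$ on $M$ and $M^\vee$.

First, there are finitely many orbits, represented by the partial permutation matrices. The stabilizers are connected, being unit groups of finite dimensional algebras.

Second, if $O\subset M$ is an orbit, then there are a word $\mathbf u$ and a $B$-stable *linear* subspace $L\subset M$ such that the action gives a proper surjection
$$G(\mathbf u)\times^BL\longrightarrow\overline O.\tag{2.2.2.1}$$

To see this, let $r$ be the rank of the elements of $O$, and put $f_0=\sum_{i+j=r+1}e_i\otimes e'_j$. The orbit $Bf_0$ is dense in the span $L$ of the $e_i\otimes e'_j$ with $i+j\leq r+1$. Write $O=Byxf_0$, where $x\in\mathfrak S_r\subset\mathrm{GL}(V)$, and $y$ is a pair of permutations that are increasing on $\{1,\ldots,r\}$.

The second factor of $B$ acts transitively on $Bf_0$ and commutes with $x$, so $BxBf_0=Bxf_0$. The group $B$ acts on $k^r\otimes k^r$ through the Borel subgroup of $\mathrm{GL}_r\times\mathrm{GL}_r$, and $y$ conjugates this subgroup into $B$. So $ByBxf_0=O$. Thus $O=ByB\cdot BxB\cdot f_0$, and we can take for $\mathbf u$ the concatenation of reduced words for $y$ and $x$.

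**2.2.3.** *Lemma. — Let each of $Q_1,\ldots,Q_t$ be either $B$ or a minimal parabolic subgroup. Let $f'\in M^\vee$, and let $\Omega\subset M^\vee$ be locally closed and $B$-stable. Then*
$$C=\big\{(g_1,\ldots,g_t)\in Q_1\times\cdots\times Q_t\bigm|g_1\cdots g_tf'\in\Omega\big\}$$
*has property* (A).

*Proof.* We use induction on $t$, the case $t=0$ being trivial. Stratify $C$ according to the orbit $Bf''$ that contains $g_2\cdots g_tf'$. The variety
$$C'=\big\{(g_2,\ldots,g_t,b)\bigm|b\in B,\ g_2\cdots g_tf'=bf''\big\}$$
is a torsor, under the stabilizer of $f''$, over a variety to which the induction hypothesis applies. So $C'$ has (A).

The pull-back of our stratum to this torsor is isomorphic, via $g_1\mapsto g_1b$, to $\Phi\times C'$, where $\Phi=\{g\in Q_1\mid gf''\in\Omega\}$. Now $\Phi$ is a $B$-torsor over a locally closed subset of $B\backslash Q_1$, which is a point or a projective line. Hence $\Phi$ has (A), and we conclude by 1.1.3. ∎

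**2.2.4.** *Lemma. — For all $f_1\in M$ and $f'\in M^\vee$, the variety $R=\{g\in\Pi(\mathbf s)\mid\langle f_1,gf'\rangle=0\}$ has property* (A).

*Proof.* The idea is to let $f_1$ vary until the equation becomes linear. For a subvariety $\Omega\subset M$ put
$$R_\Omega=\big\{(f,g)\in\Omega\times\Pi(\mathbf s)\bigm|\langle f,gf'\rangle=0\big\}.$$
Let $O=Bf_1$. The map $B\times R\to R_O$ given by $(b,g)\mapsto(bf_1,bg)$ is a torsor under the stabilizer of $f_1$. Also, $R_O$ is open in $R_{\overline O}$. So it suffices to prove (A) for $R_{\overline O}$, and hence for its pull-back along (2.2.2.1).

Over this pull-back we have a torsor, under a power of $B$, with total space
$$R'=\big\{(g',g,f)\in\Pi(\mathbf u)\times\Pi(\mathbf s)\times L\bigm|\langle f,g'^{-1}gf'\rangle=0\big\}.$$
Let $C\subset\Pi(\mathbf u)\times\Pi(\mathbf s)$ be the closed subset where $g'^{-1}gf'\in L^\perp$. By 2.2.3, both $C$ and its complement have (A). Over $C$ the variety $R'$ is a vector bundle of rank $\dim L$. Over the complement it is a vector bundle of rank $\dim L-1$. Hence $R'$ has (A). ∎

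**2.2.5.** *Proposition. — For every word $\mathbf s$ in $G$, the space $H^*\big(\overline X(\mathbf s)\times\mathcal Q\big)^{G^F}$ is spanned by algebraic cycles.*

*Proof.* We follow the pattern of the proof of the orthogonality relations in [7], §6. Stratify $\overline X(\mathbf s)\times\mathcal Q$ according to the $G$-orbit of $(B_0,[f])$ in $\mathcal B\times\mathbb P(M)$. There are finitely many strata, and they are $G^F$-stable. Let $Z$ be the stratum that corresponds to the orbit of $(B,[f_1])$. The stabilizer $H$ of this point is generated by the scalars and the stabilizer of $f_1$ in $B$. So it is connected and solvable.

Let $\widetilde Z\to Z$ be the $H$-torsor of all $g\in G$ that take $(B,[f_1])$ to $(B_0,[f])$. Translate the gallery by $g^{-1}$, and put $h=g^{-1}F(g)$. By Lang's theorem this identifies $\widetilde Z/G^F$ with the subvariety of $G(\mathbf s)$ defined by
$$\langle f_1,hF(f_1)\rangle=0.$$
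By 2.2.4 and 1.1.3(iii) this subvariety has (A). Therefore $(\widetilde Z,G^F)$ has (A), and so does $(Z,G^F)$. Now apply 1.1.3(i). ∎

### 2.3. Occurrence of the unipotent representations

We write $X_n(w)$, $\overline X_n(\mathbf s)$ for the varieties attached to $U_n$, and $\mathcal Q_{n,m}$ for the hypersurface of 2.2.1.

**2.3.1.** An irreducible representation of $U_n(q)$ is *unipotent* if it occurs in some $H^i_c(X_n(w))$. The set of these is stable under duality. Its cardinality is the number $\mathrm p(n)$ of partitions of $n$; see [7] and [15].

The unipotent representations are also exactly those that occur in some $H^i(\overline X_n(\mathbf s))$. In one direction, use the normal crossings compactification of 2.1.1. In the other, note that the higher direct images of the constant sheaf under $\overline X_n(\mathbf s)\to\mathcal B$ are pulled back from equivariant sheaves on $\mathcal B\times\mathcal B$. So on each $X_n(w)$ they are constant, with trivial action of $U_n(q)$.

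The following proposition is a form of the theta correspondence for unipotent representations, for which see Srinivasan [22] and Adams and Moy [1]. We give a direct proof, valid for all $q$. It counts points in the manner of Shintani descent, as in Digne and Michel [8].

**2.3.2.** *Proposition. — Let $n\geq 2$. Every unipotent representation of $U_n(q)$ occurs in $H^*\big(\overline X_m(\mathbf s')\times\mathcal Q_{n,m}\big)^{U_m(q)}$ for some $m$ with $1\leq m<n$ and some word $\mathbf s'$.*

*Proof.* Call a unipotent representation *good* if its dual occurs in such a space. The trivial representation is good, as it occurs in $H^0(\mathcal Q_{n,1})$. It suffices to show that there are at least $\mathrm p(n)$ good representations.

Traces on cohomology will be alternating sums. For a unipotent $\rho$ define a function on $\mathfrak S_n$ by
$$\varphi_\rho(w)=\operatorname{tr}\Big(F^2\Bigm|\operatorname{Hom}_{U_n(q)}\big(\rho,H^*_c(X_n(w))\big)\Big).$$
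Let $\mathcal S$ be the span of the $\varphi_\rho$ with $\rho$ good. We shall prove that $\dim\mathcal S\geq\mathrm p(n)$.

Fix $m$ with $1\leq m<n$. For $(w,w')\in\mathfrak S_n\times\mathfrak S_m$ put $T=X_n(w)\times X_m(w')\times\mathcal Q_{n,m}$, and let
$$N(w,w')=\operatorname{tr}\big(F^2\bigm|H^*_c(T)^{G^F}\big).$$
By the Künneth formula and 2.3.1, the function $N(-,w')$ lies in $\mathcal S$.

The map $(g,z)\mapsto(gF(g)^{-1},gz)$ identifies $(G\times T)/G^F$ with the variety $\mathcal Z$ of triples $(h,B',[f])$ such that $B'$ and $hF(B')h^{-1}$ are in relative position $(w,w')$ and $\langle f,hF(f)\rangle=0$. Write $\kappa=\mathbb F_{q^2}$. Translations act trivially on $H^*_c(G)$, so the trace formula gives
$$N(w,w')=\#\mathcal Z(\kappa)\big/\#G(\kappa).\tag{2.3.2.1}$$
The same computation for $X_n(w)$ alone gives $\varphi_1(w)=q^{2\ell(w)}$.

We rewrite (2.3.2.1) as the trace of an operator. Let $\mathcal F$ be the space of functions on $\mathcal B(\kappa)\times\mathbb P(M)(\kappa)$. The Hecke algebra $\mathcal H$ of $G(\kappa)=\mathrm{GL}_n(\kappa)\times\mathrm{GL}_m(\kappa)$, with its standard basis $T_x$, acts on $\mathcal F$ through the first variable. Define an operator $K$ on $\mathcal F$ by
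$$(K\phi)(B',[f])=\sum_{[f']\,:\,\langle f,F(f')\rangle=0}\phi\big(F(B'),[f']\big).$$
It is invertible, because the incidence matrix of points and hyperplanes in a finite projective space of positive dimension is invertible. It normalizes the action of $G(\kappa)$, on which $F$ is an involution. Averaging over $G(\kappa)$, we see that (2.3.2.1) says
$$N(w,w')=\operatorname{tr}\big(T_{(w,w')}K\bigm|\mathcal F^{G(\kappa)}\big).$$
If $w_0$ is the longest element, then $KT_xK^{-1}=T_{w_0xw_0}=T_{w_0}T_xT_{w_0}^{-1}$. So $K'=T_{w_0}^{-1}K$ is an automorphism of the $\mathcal H$-module $\mathcal F^{G(\kappa)}$.

For a partition $\lambda$, let $\pi_\lambda$ be the corresponding unipotent representation of the general linear group over $\kappa$, with $\pi_{(n)}$ trivial. It is self-dual. Let $\chi_\lambda$ be the corresponding character of the Hecke algebra, and put $\psi_\lambda(w)=\chi_\lambda(T_wT_{w_0})$. The functions $\psi_\lambda$ are linearly independent. We obtain
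$$N(w,w')=\sum_{\lambda\vdash n,\ \mu\vdash m}a_{\lambda\mu}\,\psi_\lambda(w)\,\psi_\mu(w').$$
Here $a_{\lambda\mu}$ is the trace of $K'$ on a multiplicity space, whose dimension $c_{\lambda\mu}$ is the multiplicity of $\pi_\lambda\otimes\pi_\mu$ in the functions on $\mathbb P(M)(\kappa)$. In particular, $a_{\lambda\mu}=0$ if $c_{\lambda\mu}=0$, and $a_{\lambda\mu}\neq 0$ if $c_{\lambda\mu}=1$. By the independence of the $\psi_\mu$,
$$\sum_\lambda a_{\lambda\mu}\psi_\lambda\in\mathcal S\qquad\text{for every }\mu\vdash m.\tag{2.3.2.2}$$

The space of functions on the matrices of rank $r$ is parabolically induced from the regular representation of $\mathrm{GL}_r(\kappa)$. Hence, by Pieri's rule, $c_{\lambda\mu}$ is the number of non-empty partitions $\nu$ such that both $\lambda/\nu$ and $\mu/\nu$ are horizontal strips. Such a $\nu$ contains $\bar\lambda=(\lambda_2,\lambda_3,\ldots)$ and has size at most $m$. So $c_{\lambda\mu}=0$ if $\lambda_1<n-m$. If $\lambda_1=n-m$, then $c_{\lambda\mu}$ is $1$ for $\mu=\bar\lambda$ and is $0$ otherwise.

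We now prove that $\psi_\lambda\in\mathcal S$ for all $\lambda\vdash n$, by descending induction on $\lambda_1$. The function $\psi_{(n)}$ is a multiple of $\varphi_1$. For $\lambda\neq(n)$, apply (2.3.2.2) with $m=n-\lambda_1$ and $\mu=\bar\lambda$. The coefficient of $\psi_\lambda$ is non-zero, and all other partitions that occur have a larger first part. This completes the induction, and so $\dim\mathcal S\geq\mathrm p(n)$. ∎

**2.3.3.** *Proof of Theorem 2.1.2.* For $n=1$ the varieties are points. Let $n\geq 2$, and let $\rho$ be an irreducible constituent of $H^*(\overline X_n(\mathbf s))$. By 2.3.2 it occurs in $H^*(Z')^{U_m(q)}$, where $Z'=\overline X_m(\mathbf s')\times\mathcal Q_{n,m}$ and $m<n$. By induction and 1.1.4, $Z'$ has property (S).

Let $U_m(q)$ act trivially on $\overline X_n(\mathbf s)$. The $\rho$-isotypic part of $H^*(\overline X_n(\mathbf s))$ is then spanned by the images of the $G^F$-equivariant linear maps
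$$H^*(Z')\longrightarrow H^*\big(\overline X_n(\mathbf s)\big).$$
By Poincaré duality, these maps are the $G^F$-invariant classes on $\overline X_n(\mathbf s)\times\overline X_m(\mathbf s')\times\mathcal Q_{n,m}$. By 2.2.5 they are linear combinations of algebraic correspondences. Hence their images lie in $S_*(\overline X_n(\mathbf s))$. ∎

## §3. Application to unitary Shimura varieties

### 3.1. The skeleta of the Ekedahl-Oort stratification

**3.1.1.** We fix a PEL moduli problem with good reduction at $p>2$, with sufficiently small level away from $p$, as in [16], 3.1. We assume that its algebra is simple, with an involution of the second kind. The centre is then a CM field $\widetilde K$, with totally real subfield $K$. The associated reductive group $\mathcal G$ over $\mathbb Z_p$ has all geometric simple factors of type $A_{n-1}$, and we assume $n\geq 3$. Let $\mu$ be the minuscule cocharacter of the datum. Let $X$ be the special fibre over $k$ determined by an embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_p$. It is smooth and quasi-projective. We assume that its dimension $d$ is positive; then $d\geq n-1$.

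The embedding assigns to each real place of $K$ a prime above $p$. We say that the reduction is *inert* if each real place with indefinite signature gives a prime that is inert in $\widetilde K$. Equivalently, each simple factor of $\mathcal G^{\rm ad}_{\mathbb Q_p}$ on which $\mu$ is non-trivial is a restriction of scalars of an unramified non-split $\mathrm{PU}_n$. We assume this from now on. It holds for a set of $p$ of positive density, for instance when the Frobenius at $p$ is complex conjugation on the Galois closure of $\widetilde K$.

**3.1.2.** Let $W=W(k)$, with Frobenius $\sigma$. Let $\mathcal K=\mathcal G(W)$, and let $\mathcal I\subset\mathcal K$ be the standard Iwahori subgroup. After a choice of trivialization, the Dieudonné module of a point $x\in X(k)$ has Frobenius $b\sigma$ with $b\in\mathcal K\mu(p)\mathcal K$.

We index the Ekedahl-Oort strata $X^w$ by the elements $w$ of the extended affine Weyl group that lie in $\mathcal K\mu(p)\mathcal K$ and are shortest in their coset $W_0w$, where $W_0$ is the finite Weyl group. They all have the form $w=w_a\tau$, with $w_a$ in the affine Weyl group and $\tau$ a fixed element of length $0$. We use the following results.

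(a) The stratum $X^w$ is smooth of pure dimension $\ell(w)$, and its closure is a union of strata. See [16] and [27], and [20] for this indexing.

(b) A point lies in $X^w$ if and only if the trivialization can be chosen with $b\in\mathcal Iw\mathcal I$. See [26], Thm. 1.1, and [20].

(c) On the closure of $X^w$, some positive power of the Hodge line bundle $\omega$ has a section whose non-vanishing locus is $X^w$. See [6] and [9].

Let $X_m$ be the union of the strata with $\ell(w)\leq m$. It is closed, and we give it the reduced structure.

**3.1.3.** *Lemma. — Suppose $X$ is proper. Then $H_i(X_m)\to H_i(X)$ is surjective for $i\leq m$. If $d\geq 3$, then $\operatorname{Pic}(X)\to\operatorname{Pic}(X_3)$ has torsion cokernel.*

*Proof.* The bundle $\omega$ is ample. Let $1\leq m\leq d$. For $\ell(w)=m$, a high power of the section in (c) extends by zero to $X_m$. Adding suitable powers, we get a section of a power of $\omega$ on $X_m$ with zero set $X_{m-1}$. By descending induction and Krull's theorem, each $X_m$ has pure dimension $m$. The complement $X_m\setminus X_{m-1}$ is smooth, affine and dense.

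By Artin's vanishing theorem and duality, $H^i_c(X_m\setminus X_{m-1})=0$ for $i<m$. This gives the first assertion. The second follows by applying 1.2.1 to $X_m$ for $m=4,\ldots,d$. ∎

**3.1.4.** Choose a representative of $\tau$ that is defined over a finite extension of $\mathbb Q_p$, and put $\sigma_\tau=\operatorname{Int}(\tau)\circ\sigma$. Let $\mathbb J$ be the group of fixed points of $\sigma_\tau$ in $\mathcal G(W[1/p])$.

Consider a simple factor of $\mathcal G^{\rm ad}_{\mathbb Q_p}$ on which $\mu$ is non-trivial, belonging to a prime with residue field $\mathbb F_q$, where $q=p^f$. Its affine Dynkin diagram consists of $f$ polygons with $n$ vertices, which $\sigma_\tau$ permutes cyclically. Since the prime is inert and $\tau$ acts by rotations, $\sigma_\tau^f$ acts on each polygon as a reflection. This has two consequences.

First, $\sigma_\tau$ has at least $n/2$ orbits on the diagram.

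Second, a proper $\sigma_\tau$-stable subset of the diagram is a union of paths, and the reflection either reverses a path or exchanges it with another. The reductive quotient of the corresponding parahoric subgroup, with Frobenius $\sigma_\tau$, is therefore a group to which Theorem 2.1.2 applies.

**3.1.5.** *Lemma. — If $m<n/2$, then there is a surjective morphism $Y_m\to X_m$, where $Y_m$ is smooth and projective and has property* (S).

*Proof.* The construction is the one used in [10]. Let $w=w_a\tau$ have length at most $m$, and let $\mathbf s$ be a reduced word for $w_a$. It involves only factors on which $\mu$ is non-trivial. In each of these it misses a $\sigma_\tau$-orbit, because its length is less than $n/2$. So the orbits of its letters define a $\sigma_\tau$-stable parahoric subgroup $\mathcal P\supset\mathcal I$. Let $\overline X(\mathbf s)$ be the variety attached to the reductive quotient of $\mathcal P$. It has (S), by 3.1.4 and 2.1.2.

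Let $x\in X^w(k)$, and choose $b\in\mathcal Iw\mathcal I\subset\mathcal P\tau$ as in (b). By Lang's theorem, $b=g^{-1}\tau\sigma(g)$ for some $g\in\mathcal P$. So $g$ identifies the isocrystal of $x$ with the standard one, with Frobenius $\tau\sigma$. By [19], Thm. 6.21, and [30], Prop. 3.11, this gives a morphism of perfect schemes
$$\Theta\colon X_\mu(\tau)=\big\{g'\mathcal K\bigm|g'^{-1}\tau\sigma(g')\in\mathcal K\mu(p)\mathcal K\big\}\longrightarrow X^{\rm perf}$$
that sends $g\mathcal K$ to $x$.

The quotient $\mathcal P/\mathcal I$ is the perfection of the flag variety of the reductive quotient of $\mathcal P$. In it, the Deligne-Lusztig variety $X(w_a)$ is defined by the condition $g'^{-1}\tau\sigma(g')\in\mathcal Iw\mathcal I$, and it contains $g\mathcal I$. Since $\mu$ is minuscule, $X_\mu(\tau)$ is closed in the affine Grassmannian. So $\overline X(\mathbf s)^{\rm perf}$ maps to $X_\mu(\tau)$. Composing with $\Theta$ and a power of Frobenius, we get a morphism $\overline X(\mathbf s)\to X$. Its image contains $x$, and by (b) it lies in the closure of $X^w$.

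As $x$ varies, only finitely many images occur. Indeed, $\Theta$ is determined by the point $\Theta(\mathcal K)$ together with a trivialization of its Dieudonné module in which the Frobenius is $\tau\sigma$. This point lies in $X^\tau$, which is finite by (a). The trivializations form a torsor under the compact group $\mathbb J\cap\mathcal K$. Its subgroup $\mathbb J\cap\mathcal K\cap\mathcal P$ has finite index and preserves $X(w_a)$.

We can therefore take for $Y_m$ a finite disjoint union of varieties $\overline X(\mathbf s)$. ∎

### 3.2. Algebraic cycles

**3.2.1.** *Proof of the Theorem of the introduction.* Let $i\leq m<n/2$. The space $H_i(X)$ is pure of weight $-i$. So by 3.1.3 the map $P_i(X_m)\to H_i(X)$ is surjective. By 3.1.5 and 1.1.1 it follows that
$$H_i(Y_m)\longrightarrow H_i(X)\quad\text{is surjective.}\tag{3.2.1.1}$$
Since $Y_m$ has (S), we get $H^{2d-i}(X)=H_i(X)=S_i(X)$. Together with (1.1.2.1) this proves (i).

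Now let $n\geq 7$, so that we may take $m=3$. Let $\alpha\in H^2(X)$. By (1.1.2.1), $H^2(Y_3)$ is spanned by divisor classes. By 1.2.2, the pull-back of $\alpha$ to $Y_3$ is a linear combination of classes of line bundles pulled back from $X_3$. By 3.1.3, powers of these line bundles extend to $X$. Finally, $H^2(X)\to H^2(Y_3)$ is injective, by (3.2.1.1). So $\alpha$ is a linear combination of divisor classes, which proves (ii).

The Tate conjecture in these degrees, over any finite field of definition of $X$, follows by averaging cycles over the Galois group. ∎

**3.2.2.** *Corollary. — Suppose $X$ is proper. For $i<n/2$, a power of Frobenius acts on $H^i(X)$ as a scalar. For cycles of codimension less than $n/4$, numerical equivalence coincides with $l$-adic homological equivalence.*

*Proof.* Finitely many correspondences suffice to span $H_i(X)$. They are defined over a finite field over which the Frobenius of $E$ is a scalar. This gives the first assertion. For the second, a numerically trivial cycle of codimension $j<n/4$ pairs to zero with $A_{2j}(X)=H_{2j}(X)$. ∎

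For the basic locus we need neither properness of $X$ nor a bound on the degree.

**3.2.3.** *Theorem. — The basic Newton stratum $X^{\rm bas}\subset X$ has property* (S). *In particular, for every $j$ the space $P_{2j}(X^{\rm bas})$ is spanned by algebraic cycles, so the homological Tate conjecture of* [13] *holds for $X^{\rm bas}$.*

*Proof.* By [19], Thm. 6.30, the perfection of $X^{\rm bas}$ is a finite disjoint union of quotients $\Gamma\backslash X_\mu(\tau)$. Here $\Gamma\subset\mathbb J$ is discrete and cocompact, and acts freely.

In the affine flag variety, let $X_y(\tau)$ be the affine Deligne-Lusztig variety attached to an element $y$. Let $\mathcal X$ be the union of the $X_y(\tau)$ for $y$ in the $\mu$-admissible set. It is closed, and by 3.1.2(b) it maps onto $X_\mu(\tau)$. By 1.1.3(ii) it suffices to prove (S) for $\Gamma\backslash\mathcal X$.

We use Deligne-Lusztig reduction; see He [11], Prop. 4.2 and Thm. 4.8, whose proofs apply to the Witt vector affine flag variety of [30]. It gives a finite $\mathbb J$-equivariant stratification of each $X_y(\tau)$. Every stratum is obtained from a space $\mathbb J\times^{\mathbb J\cap\mathcal P}X(u)$ by repeatedly passing to an $\mathbb A^1$-bundle or to an open subset of one. Here $\mathcal P$ is a $\sigma_\tau$-stable parahoric subgroup as in 3.1.4, and $X(u)$ is a Deligne-Lusztig variety of its reductive quotient.

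By 2.1.2 and 1.1.3, the part of the stratum lying over one copy of $X(u)$ has (S). The group $\Gamma$ has finitely many orbits on $\mathbb J/(\mathbb J\cap\mathcal P)$, with finite stabilizers. So $\Gamma\backslash\mathcal X$ has a finite stratification by varieties with (S), and we conclude by 1.1.3(i). ∎

### 3.3. Some examples

**3.3.1.** Take a Hermitian space of dimension $n$ over $\widetilde K$, with $K\neq\mathbb Q$. Suppose it has signature $(a,n-a)$ at one real place, with $1\leq a\leq n/2$, and is definite at the others. Then $X$ is proper, of dimension $a(n-a)$. For a suitable level, theta series give non-zero holomorphic $a$-forms on the complex variety $X_{\mathbb C}$; see Anderson [2]. Fix such a level.

For $a=2$ and $n\geq 7$ we have $h^{2,0}(X_{\mathbb C})>0$. At every inert prime $p>2$ of good reduction, the Picard number of $X$ equals $b_2$. So it exceeds the Picard number of $X_{\mathbb C}$ by at least $2h^{2,0}$.

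For $a=2j$ and $n>4j$ we have $h^{2j,0}(X_{\mathbb C})>0$. So the reductions of cycles from characteristic $0$ span a proper subspace of $H_{2j}(X)$. By the proof in 3.2.1, all of $H_{2j}(X)$ is spanned by $j$-dimensional cycles contained in the closures of the Ekedahl-Oort strata of dimension $2j$.

## References

[1] J. Adams and A. Moy, *Unipotent representations and reductive dual pairs over finite fields*, Trans. A.M.S. **340** (1993).

[2] G.W. Anderson, *Theta functions and holomorphic differential forms on compact quotients of bounded symmetric domains*, Duke Math. J. **50** (1983).

[3] N. Bergeron, J. Millson and C. Moeglin, *The Hodge conjecture and arithmetic quotients of complex balls*, Acta Math. **216** (2016).

[4] B. Bhatt and A.J. de Jong, *Lefschetz for local Picard groups*, Ann. Sci. Éc. Norm. Sup. **47** (2014).

[5] B. Bhatt and P. Scholze, *Projectivity of the Witt vector affine Grassmannian*, Invent. Math. **209** (2017).

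[6] G. Boxer, *Torsion in the coherent cohomology of Shimura varieties and Galois representations*, thesis, Harvard University, 2015.

[7] P. Deligne and G. Lusztig, *Representations of reductive groups over finite fields*, Ann. Math. **103** (1976).

[8] F. Digne and J. Michel, *Fonctions L des variétés de Deligne-Lusztig et descente de Shintani*, Mém. Soc. Math. France **20** (1985).

[9] W. Goldring and J.-S. Koskivirta, *Strata Hasse invariants, Hecke algebras and Galois representations*, Invent. Math. **217** (2019).

[10] U. Görtz and X. He, *Basic loci of Coxeter type in Shimura varieties*, Cambridge J. Math. **3** (2015).

[11] X. He, *Geometric and homological properties of affine Deligne-Lusztig varieties*, Ann. Math. **179** (2014).

[12] D. Helm, Y. Tian and L. Xiao, *Tate cycles on some unitary Shimura varieties mod $p$*, Algebra Number Theory **11** (2017).

[13] U. Jannsen, *Mixed motives and algebraic K-theory*, Lecture Notes in Math. **1400**, Springer, 1990.

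[14] S. Keel, *Basepoint freeness for nef and big line bundles in positive characteristic*, Ann. Math. **149** (1999).

[15] G. Lusztig and B. Srinivasan, *The characters of the finite unitary groups*, J. Algebra **49** (1977).

[16] B. Moonen, *A dimension formula for Ekedahl-Oort strata*, Ann. Inst. Fourier **54** (2004); math.AG/0208161.

[17] M. Morrow, *A variational Tate conjecture in crystalline cohomology*, J. Eur. Math. Soc. **21** (2019).

[18] F. Oort, *A stratification of a moduli space of abelian varieties*, in: Moduli of Abelian Varieties, Progr. Math. **195**, Birkhäuser, 2001.

[19] M. Rapoport and Th. Zink, *Period spaces for $p$-divisible groups*, Ann. Math. Studies **141**, Princeton, 1996.

[20] X. Shen, C.-F. Yu and C. Zhang, *EKOR strata for Shimura varieties with parahoric level structure*, Duke Math. J. **170** (2021).

[21] T. Shioda and T. Katsura, *On Fermat varieties*, Tôhoku Math. J. **31** (1979).

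[22] B. Srinivasan, *Weil representations of finite classical groups*, Invent. Math. **51** (1979).

[23] *The Stacks Project*, Chapter "Algebraic and Formal Geometry", Section "Application to Lefschetz theorems".

[24] Y. Tian and L. Xiao, *Tate cycles on some quaternionic Shimura varieties mod $p$*, Duke Math. J. **168** (2019).

[25] B. Totaro, *Chow groups, Chow cohomology, and linear varieties*, Forum Math. Sigma **2** (2014).

[26] E. Viehmann, *Truncations of level 1 of elements in the loop group of a reductive group*, Ann. Math. **179** (2014).

[27] E. Viehmann and T. Wedhorn, *Ekedahl-Oort and Newton strata for Shimura varieties of PEL type*, Math. Ann. **356** (2013).

[28] I. Vollaard and T. Wedhorn, *The supersingular locus of the Shimura variety of $\mathrm{GU}(1,n-1)$ II*, Invent. Math. **184** (2011).

[29] L. Xiao and X. Zhu, *Cycles on Shimura varieties via geometric Satake*, arXiv:1707.05700.

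[30] X. Zhu, *Affine Grassmannians and the geometric Satake in mixed characteristic*, Ann. Math. **185** (2017).
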